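# Simple Loops on Level-1 Surfaces and Zagier's Conjecture on Markoff Numbers

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

**1.1.** A *Markoff triple* is a solution of $a^2+b^2+c^2=3abc$ in positive integers $a\le b\le c$. Let $M(x)$ be the number of triples with $c\le x$. In 1982, Zagier [Za] proved
$$M(x)=C_0(\log 3x)^2+O(\log x\,(\log\log x)^2),\qquad C_0=0.180717\ldots$$
From computations up to $10^{1300}$, he conjectured that the error is $o(\log x)$. We prove this conjecture.

**Theorem.** *For every $\epsilon>0$,*
$$M(x)=C_0(\log 3x)^2+O\left(\frac{\log x}{(\log\log x)^{5/6-\epsilon}}\right).$$

The best earlier error term known to us is $O(\log x\log\log x)$, due to McShane and Rivin [MR1], [MR2]. It is too large to determine the $n$-th Markoff number even up to a bounded factor. Let $m_1\le m_2\le\cdots$ be the largest entries of the Markoff triples. The theorem gives the conjecture in its other usual form.

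**Corollary.** *$m_n=\frac13e^{\sqrt{n/C_0}}\,\big(1+O((\log n)^{-5/6+\epsilon})\big)$. In particular, $m_n\sim\frac13e^{\sqrt{n/C_0}}$.*

Here each triple contributes one term, as in the function $M(x)$. The Frobenius uniqueness conjecture says that the $m_n$ are distinct. We neither use it nor prove it.

**1.2.** Theorem 1.1 comes from a result on hyperbolic surfaces. Following Luo [Lu], we say that the 1-holed torus and the 4-holed sphere have *level 1*. A hyperbolic structure $X$ on such a surface is assumed to have a cusp or a geodesic boundary at each hole. Let $N_X(L)$ be the number of unoriented, non-peripheral simple closed geodesics of length at most $L$. The main result is the following.

**Theorem.** *For every level-1 hyperbolic surface $X$ there is a constant $c_X>0$ so that, for every $\epsilon>0$,*
$$N_X(L)=c_XL^2+O\big(L(\log L)^{-1/3+\epsilon}\big).$$
*If $X$ is the modular torus, then $1/3$ may be replaced by $5/6$.*

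For once-punctured tori, McShane and Rivin obtained the error term $O(L\log L)$. Mirzakhani [Mi] found the main term on all surfaces of finite type. Eskin, Mirzakhani and Mohammadi [EMM] saved a small power of $L$ from the main term on closed surfaces.

**1.3.** No power of $L$ can be saved in the error term of theorem 1.2 for all $X$.

**Theorem.** *Take a hyperbolic 1-holed torus and a non-peripheral simple closed geodesic on it. For a dense set of twist parameters along this geodesic, the twisted surface $X$ satisfies*
$$\limsup_{L\to\infty}\frac{|N_X(L)-c_XL^2|}{L/\log L}>0.$$

Thus theorem 1.2 is best possible up to a factor $(\log L)^{2/3+\epsilon}$.

**1.4.** We take the classical trace equations from the treatment of $SL(2)$ characters in [Lu]. There a character is regarded as a function on simple loops and is rebuilt from local equations. On either level-1 surface, the loops form the modular configuration and there is one equation for each triangle.

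We use that equation to rebuild the length function one triangle at a time, with upper and lower bounds for the correction at each step. The upper bound shows that very few rational directions are nearly tangent to the unit ball of the length function. The lower bound shows that each of them is nearly tangent only along a short arc. Together they give the saving. Convexity alone would not: the number of primitive lattice points in a dilated square has jumps of order $L$.

Several ingredients are due to others. The reduction to lattice points in triangles is Zagier's [Za], and the length norm is McShane and Rivin's [MR2]. Exponential estimates for the corners of its unit ball on punctured tori appear in [Do], where they are used to bound multiplicities. Our treatment of the Möbius sum follows Walfisz's work on Euler's function [Wa]; see also [BMNR] for rational polygons.

**1.5.** In §2 we collect the analytic tools. In §3 we study the length function on the modular configuration, and in §4 we count lattice points in polygons approximating its unit ball. Theorems 1.2, 1.1 and 1.3 are proved in §5, §6 and §7. Some questions are raised in §8. The appendix proves one lemma on exponential sums.

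## §2. Preliminaries on Exponential Sums

**2.1.** We write $e(x)=e^{2\pi ix}$ and $\psi(x)=x-\lfloor x\rfloor-\frac12$. The distance from $x$ to $\mathbf Z$ is $\|x\|$, and $\mu$ is the Möbius function. The letters $c,C$ denote positive constants which may change from line to line. They, and the constants in $O$, $\ll$ and $\asymp$, depend only on $X$ and $\epsilon$. We assume that $0<\epsilon<1/3$ and that $L$ is large.

We use the prime number theorem in the form
$$\sum_{k\le x}\mu(k)\ll x\,e^{-c\sqrt{\log x}}.\tag{2.1}$$

**2.2.** By a theorem of Vaaler [Va], for each $H\ge1$ there are numbers $c_h\ll1/|h|$ and $d_h\ll1/H$ so that, for all real $x$,
$$\Big|\psi(x)-\sum_{0<|h|\le H}c_he(hx)\Big|\le\sum_{|h|\le H}d_he(hx).$$
Hence, for finite families of real numbers $x_j$ and $a_j\in[-1,1]$ indexed by $I$,
$$\sum_{j\in I}a_j\psi(x_j)\ll\frac{|I|}{H}+\sum_{1\le h\le H}\frac1h\left(\Big|\sum_{j\in I}a_je(hx_j)\Big|+\Big|\sum_{j\in I}e(hx_j)\Big|\right).\tag{2.2}$$

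**2.3.** The next estimate is of a kind that goes back to Walfisz. The appendix derives the form we need from a published estimate for primes.

**Lemma.** *Suppose $\exp((\log L)^{2/3+\epsilon})\le K\le L$ and $K(\log L)^7\le Y\le L^2$. Let $f$ be $\mu$ or the constant function $1$. Then for each interval $I\subset(K,2K]$,*
$$\sum_{k\in I}f(k)\,e(Y/k)\ll K(\log L)^{-6}.$$

## §3. The Length Function and the Modular Configuration

**3.1.** Fix a level-1 hyperbolic surface $X$. A slope map ([Lu], §3.2) identifies its non-peripheral simple closed geodesics with the primitive vectors of $\mathbf Z^2$, taken up to sign. The *triangles* of the modular configuration are the triples $u,w,u+w$ with $\det(u,w)=\pm1$.

For $k=(p,q)\in\mathbf R^2$ put $|k|=|p|+|q|$. For a linear form $v$ on $\mathbf R^2$, let $|v|$ be its operator norm.

For primitive $u$, let $\ell(u)$ be the length of the corresponding geodesic and put $t(u)=2\cosh(\ell(u)/2)$. The vector $du$, $d\geq 0$, stands for $d$ parallel copies of $u$ and has length $d\,\ell(u)$.

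Resolving all crossings of two multicurves $k,k'$ to one side gives $k+k'$, and resolving them to the other side gives $k-k'$. Therefore $\ell(k+k')\le\ell(k)+\ell(k')$. The collar lemma for the geodesics $(1,0)$ and $(0,1)$ gives $\ell(k)\gg|k|$. Thus $\ell$ extends to a norm on $\mathbf R^2$, as in [MR2]. We put
$$c_X=\frac3{\pi^2}\,\mathrm{area}\{\ell\le1\}.$$

**3.2.** A *sector* $\sigma=(u,w)$ is the closed cone spanned by two integer vectors which lie in one closed quadrant and satisfy $\det(u,w)=1$. Its *mediant* is $s=u+w$. Note that $|s|=|u|+|w|$.

The sector $\sigma$ divides into $(u,s)$ and $(s,w)$. All sectors arise from the four quadrants by repeated division, and each primitive vector is an edge of some sector. The *width* of $\sigma$ is $1/(|u||w|)$. Widths add under division.

For $S\ge1$, let $\mathcal F_S$ be the set of sectors with $|u|,|w|\le S<|u+w|$. These are the cones between consecutive primitive vectors of size at most $S$. They tile the plane, there are $O(S^2)$ of them, and each has width at most $2/S$. If $S\le T$, then $\mathcal F_T$ refines $\mathcal F_S$.

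To a sector $\sigma$ we attach the number
$$D(\sigma)=\ell(u)+\ell(w)-\ell(s),$$
and the linear form $v_\sigma$ defined by $v_\sigma(u)=\ell(u)$ and $v_\sigma(w)=\ell(w)$.

**3.3.** The trace equation of a triangle bounds $D(\sigma)$ from both sides.

**Proposition.** *For each sector $\sigma$ with mediant $s$, we have $e^{-C|s|}\le D(\sigma)\ll e^{-c|s|}$.*

*Proof.* Put $x=t(u)$, $y=t(w)$ and $z=t(s)$. We first show that
$$x^2+y^2+z^2-xyz-4=-Q,\qquad 1\ll Q\ll x+y+z.\tag{3.1}$$

Let $f$ be the character of a lift of the holonomy to $SL(2,\mathbf R)$. On the torus, the boundary $b$ has $f(b)\le-2$. Proposition 3.4(a) of [Lu] then gives (3.1) with $Q=2-f(b)$.

On the sphere, the three boundary traces of a hyperbolic pair of pants have negative product. So we may choose the lift with $f\ge2$ on the four boundary components $b_r$ and $f<-2$ on all other simple loops. Proposition 3.5(a) of [Lu] gives (3.1) with
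$$Q=\sum_r f(b_r)^2+\prod_r f(b_r)+A_1x+A_2y+A_3z,$$
where each $A_i$ is a sum of two products $f(b_r)f(b_{r'})$.

Now let $z_\pm=2\cosh\frac{\ell(u)\pm\ell(w)}2$. Then $z_++z_-=xy$ and $z_+z_-=x^2+y^2-4$. So (3.1) reads
$$(z_+-z)(z-z_-)=Q.$$
Hence $z<z_+$, that is, $D(\sigma)>0$. It remains to treat sectors with $|s|$ large.

Since $\det(u,w)=1$, the vectors $u$ and $w$ are within $2/|s|$ of $\frac{|u|}{|s|}s$ and $\frac{|w|}{|s|}s$. As $\ell$ is a norm, it follows that $D(\sigma)\ll1/|s|$. Thus $z/z_+\to1$ as $|s|\to\infty$, and $x,y\ll z$.

Also $z_-/z_+\le1-c$, because $\ell(u)$ and $\ell(w)$ are bounded below. Therefore $z-z_-\asymp z$, and
$$D(\sigma)\asymp\frac{z_+-z}{z}\asymp\frac{Q}{z^2}.$$
This gives $z^{-2}\ll D(\sigma)\ll z^{-1}$. Since $\log z\asymp|s|$, the result follows. $\square$

**3.4. Corollary.** *Let $\sigma$ be a sector with mediant $s$.*

*(a) If $\sigma'\subset\sigma$ is a sector, then $|v_{\sigma'}-v_\sigma|\ll e^{-c|s|}$.*

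*(b) If $k\in\sigma$, then $|\ell(k)-v_\sigma(k)|\ll e^{-c|s|}|k|$.*

*(c) $|v_\sigma|\asymp1$.*

*Proof.* The forms attached to the two halves of $\sigma$ are
$$v_\sigma-D(\sigma)\det(u,\cdot)\quad\text{and}\quad v_\sigma-D(\sigma)\det(\cdot,w).$$
So one division changes the form by $O(|s|e^{-c|s|})$. The sizes of the mediants increase strictly along a chain of divisions, and summing gives (a).

A primitive $k\in\sigma$ is an edge of some sector $\sigma'\subset\sigma$, and then $\ell(k)=v_{\sigma'}(k)$. Thus (b) follows from (a), homogeneity and continuity.

The upper bound in (c) is (a) applied to a quadrant. The lower bound holds because $v_\sigma(u)=\ell(u)\gg|u|$. $\square$

## §4. Lattice Points in Inscribed Polygons

**4.1.** Fix a large constant $A$, and let $A\log L\le T\le2A\log L$. Let $P$ be the function on $\mathbf R^2$ which equals $v_\sigma$ on each $\sigma\in\mathcal F_T$.

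The set $\{P\le1\}$ is a symmetric polygon inscribed in the convex set $\{\ell\le1\}$. So $P$ is a norm, and each $v_\sigma$ with $\sigma\in\mathcal F_T$ has maximum $1$ on the polygon. Also $P=\ell$ on primitive vectors of size at most $T$. By corollary 3.4(b), we can choose $A$ so that
$$\ell\le P\le(1+L^{-3})\,\ell.\tag{4.1}$$

Let $2\kappa$ be the area of the polygon. Let $R(t)$ be the number of non-zero integer vectors $k$, up to sign, with $P(k)\le t$. For $\sigma=(u,w)\in\mathcal F_T$, write $\alpha=\ell(u)$, $\beta=\ell(w)$ and
$$\Psi_\sigma(t)=\sum_{0\le b\le t/\beta}\psi\Big(\frac{t-b\beta}{\alpha}\Big).$$
From now on, $\sum_\sigma$ runs over the sectors of $\mathcal F_T$ in the upper half-plane.

**Lemma.** *For all $t\ge0$, $\ R(t)=\kappa t^2-\sum_\sigma\Psi_\sigma(t)+O(T^3)$.*

*Proof.* The number of vectors $au+bw$ with $a\ge1$, $b\ge0$ and $a\alpha+b\beta\le t$ is
$$\sum_{0\le b\le t/\beta}\Big\lfloor\frac{t-b\beta}{\alpha}\Big\rfloor=\frac{t^2}{2\alpha\beta}+\frac{t}{2\alpha}-\frac{t}{2\beta}-\Psi_\sigma(t)+O(T).$$
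Now sum over $\sigma$. The quadratic terms add up to $\kappa t^2$. The linear terms telescope to zero, since $\ell(1,0)=\ell(-1,0)$. $\square$

**4.2.** The sum $\Psi_\sigma$ can be large only if the side of the polygon in $\sigma$ is nearly parallel to a short integer vector. Call $\sigma\in\mathcal F_T$ *resonant* with a non-zero $n\in\mathbf Z^2$ if $|v_\sigma(n)|\le L^{-1/5}$. Let $W(n)$ be the total width of the sectors resonant with $n$.

We shall use the identity, valid for any linear form $v=(v_1,v_2)$,
$$v(k)\,k'-v(k')\,k=\det(k,k')\,(-v_2,v_1).\tag{4.2}$$

**Lemma.** *(a) There are $O((\log T)^2)$ primitive vectors $n$ with $|n|\le T^5$ and $W(n)\ne0$.*

*(b) Let $S=c_1\log L$, where $c_1>0$ is a small enough constant. For each $n$, the sectors resonant with $n$ lie in at most four sectors of $\mathcal F_S$. In particular, $W(n)\ll1/T$.*

*Proof.* (a) Let $S'=C_1\log T$ with $C_1$ a large constant. Each $\sigma\in\mathcal F_T$ lies in some $\rho\in\mathcal F_{S'}$, and $|v_\sigma-v_\rho|\le T^{-11}$ by corollary 3.4(a). If $\sigma$ is resonant with $n$ and $|n|\le T^5$, then $v_\rho(n)\ll T^{-6}$.

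Two such vectors $n,n'$ belonging to the same $\rho$ satisfy $\det(n,n')\ll1/T$, by (4.2) and corollary 3.4(c). So they are parallel. Since $\mathcal F_{S'}$ has $O((\log T)^2)$ elements, part (a) follows.

(b) Let $\xi$ be a linear form with $\xi(n)=0$ whose maximum on $\{P\le1\}$ is $1$. If $\sigma$ is resonant with $n$, then $v_\sigma$ is within $O(L^{-1/5})$ of a multiple of $\xi$. Both forms have maximum $1$ on the polygon, so $v_\sigma=\pm\xi+O(L^{-1/5})$. Hence $\sigma$ or $-\sigma$ lies in the convex cone
$$\mathcal K=\{k:\ \xi(k)\ge(1-L^{-1/6})P(k)\}.$$

Suppose $\mathcal K$ contains a sector $\rho=(u,w)\in\mathcal F_S$. Its mediant $s$ has $|s|\le2S\le T$. Therefore
$$\ell(s)=P(s)\ge\xi(u)+\xi(w)\ge(1-L^{-1/6})(\ell(u)+\ell(w)),$$
and $D(\rho)\ll SL^{-1/6}$. But proposition 3.3 gives $D(\rho)\ge e^{-2CS}\ge L^{-1/10}$ if $c_1$ is small. This is a contradiction.

So $\mathcal K$ contains no sector of $\mathcal F_S$. Being convex, it lies in the union of two adjacent ones. $\square$

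**4.3.** The *modular torus* is the once-punctured torus on which some triangle has traces $(3,3,3)$. All its traces $t(u)$ are integers, and each triangle satisfies $x^2+y^2+z^2=xyz$. This arithmetic improves lemma 4.2(b).

**Lemma.** *If $X$ is the modular torus and $|n|\le T^5$, then $W(n)\ll|n|^{1/2}T^{-3/2}$.*

*Proof.* Let $S$ be as in lemma 4.2(b), and let $\rho\in\mathcal F_S$ contain a sector resonant with $n$. Name its edges $u,w$ so that $|u|\le|w|$. The width of $\rho$ is at most $2/(|u|S)$. It therefore suffices to prove $|n||u|^2\gg\log L$.

By corollary 3.4(a), the forms of the sectors spanned by $u$ and $w+ju$ converge as $j\to\infty$. Their limit $v$ satisfies $|v-v_\rho|\ll e^{-cS}$, and so does the form of the resonant sector. Hence
$$|v(n)|\ll L^{-c}.\tag{4.3}$$

Choose $w_0\in w+\mathbf Zu$ with $|w_0|\ll|u|$. Put $x=t(u)=\lambda+\lambda^{-1}$ with $\lambda>1$, and $t_j=t(w_0+ju)$. Since $x\ge3$ is an integer, $\lambda$ is a real quadratic unit of norm $1$.

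The recursion $t_{j+1}+t_{j-1}=xt_j$ ([Lu], proposition 3.4(b)) gives
$$t_j=a\lambda^j+a'\lambda^{-j},\qquad a=\frac{t_1-\lambda^{-1}t_0}{\lambda-\lambda^{-1}},$$
where $a'$ is the Galois conjugate of $a$. Thus
$$v(u)=2\log\lambda,\qquad v(w_0)=\lim_{j\to\infty}\big(\ell(w_0+ju)-j\ell(u)\big)=2\log a.$$

The equation $x^2+t_0^2+t_1^2=xt_0t_1$ says that $aa'=x^2/(x^2-4)$. So $a$ has norm greater than $1$. It follows that $\lambda$ and $a$ are multiplicatively independent.

Write $n=pu+qw_0$. Then $|p|,|q|\ll|n||u|$, and $v(n)=2\log\theta$ with $\theta=\lambda^pa^q\ne1$. The numbers $\lambda$ and $a$ have logarithmic height $O(|u|)$, so $\theta$ has logarithmic height $O(|n||u|^2)$ and degree at most $2$. Liouville's inequality gives $|v(n)|\ge\exp(-C|n||u|^2)$. Comparing this with (4.3) finishes the proof. $\square$

**4.4.** Put $\gamma=3/2$ if $X$ is the modular torus, and $\gamma=1$ otherwise.

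**Proposition.** *If $\sqrt L\le t\le L$, then $\ \sum_\sigma|\Psi_\sigma(t)|\ll t\,(\log T)^3\,T^{-\gamma}$.*

*Proof.* Apply (2.2) with $H=T^4$ and sum the geometric series. This gives
$$\Psi_\sigma(t)\ll\frac tH+\sum_{1\le h\le H}\frac1h\min\Big(\frac t\beta,\ \frac1{\|h\beta/\alpha\|}\Big).$$
There are $O(T^2)$ sectors. So the terms $t/H$, together with the terms for which $\|h\beta/\alpha\|>L^{-1/4}$, contribute $O(t/T^2)$ in all.

For each remaining pair $(\sigma,h)$, let $p$ be the integer nearest to $h\beta/\alpha$, and put $n=hw-pu$. Then
$$|v_\sigma(n)|=|h\beta-p\alpha|\le L^{-1/5},\qquad \det(u,n)=h.$$
Thus $\sigma$ is resonant with $n$, and the pair $(\sigma,n)$ determines $h$.

By (4.2) with $k=u$ and $k'=n$, we have $h\asymp|u||n|$. Hence $|n|\le T^5$, and the pair contributes
$$\ll\frac{t}{\beta h}\asymp\frac{t}{|u||w||n|}.$$
The remaining pairs therefore contribute
$$\ll t\sum_{0<|n|\le T^5}\frac{W(n)}{|n|}.$$

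Write $n=jn_0$ with $j\ge1$ and $n_0$ primitive. Then $W(n)\le W(n_0)$. By lemmas 4.2(b) and 4.3, $W(n_0)/|n_0|\ll T^{-\gamma}$. By lemma 4.2(a), only $O((\log T)^2)$ vectors $n_0$ contribute. The sum of $1/j$ gives one more factor $\log T$. $\square$

## §5. The Proof of Theorem 1.2

**5.1.** We keep the notation of §4. Let $\Pi(L)$ be the number of primitive vectors $u$, up to sign, with $P(u)\le L$. By Möbius inversion,
$$\Pi(L)=\sum_{k\ge1}\mu(k)R(L/k).$$
We shall prove
$$\Pi(L)=\frac6{\pi^2}\kappa L^2+O\big(L(\log L)^{2/3-\gamma+2\epsilon}\big).\tag{5.1}$$
We divide the sum at
$$K_0=\exp\big((\log L)^{2/3+\epsilon}\big)\quad\text{and}\quad K_1=L(\log L)^{-10}.$$

**5.2.** Consider first $k>K_1$. Interchanging the sums gives
$$\sum_{k>K_1}\mu(k)R(L/k)=\sum_{\pm n\ne0}\ \sum_{K_1<k\le L/P(n)}\mu(k).$$
Only $O((\log L)^{20})$ vectors $n$ give a non-empty inner sum. By (2.1), the total is $O(Le^{-c\sqrt{\log L}})$. By (2.1) and partial summation, $L^2\sum_{k>K_1}\mu(k)/k^2$ satisfies the same bound.

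For $k\le K_1$ we use lemma 4.1. Its error terms add up to $O(K_1T^3)$. Therefore
$$\Pi(L)=\frac6{\pi^2}\kappa L^2-\sum_{k\le K_1}\mu(k)\sum_\sigma\Psi_\sigma(L/k)+O\big(L(\log L)^{-7}\big).\tag{5.2}$$

**5.3.** Next consider $K_0<k\le K_1$. Fix $\sigma$ and a dyadic range $K<k\le2K$ with $K_0\le K\le K_1$. The corresponding part of the sum in (5.2) is
$$\sum_{0\le b\le L/(K\beta)}\ \sum_{k\in I_b}\mu(k)\,\psi\Big(\frac{L}{\alpha k}-\frac{b\beta}{\alpha}\Big),$$
where $I_b$ is the interval of those $k\in(K,2K]$ with $k\le K_1$ and $b\beta k\le L$.

Apply (2.2) to the inner sum with $H=(\log L)^5$. The exponential sums which occur are those of lemma 2.3 with $Y=hL/\alpha$, multiplied by constants of modulus $1$. Since $1\ll\alpha\ll\log L$, we have $K(\log L)^7\le Y\le L^2$. So the inner sum is $O(K(\log L)^{-5})$.

There are $O(L/K)$ values of $b$, $O(\log L)$ dyadic ranges and $O((\log L)^2)$ sectors. Hence the range $K_0<k\le K_1$ contributes $O(L(\log L)^{-2})$ to (5.2).

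**5.4.** Finally, if $k\le K_0$, then $L/k\ge\sqrt L$. By proposition 4.4, these terms contribute
$$\ll L(\log T)^3\,T^{-\gamma}\sum_{k\le K_0}\frac1k\ll L(\log L)^{2/3-\gamma+2\epsilon}.$$
This proves (5.1).

Now take $T=\frac32A\log L$. This value is admissible in §4.1 both for $L$ and for $L'=L(1+L^{-3})$. By (4.1),
$$\Pi(L)\le N_X(L)\le\Pi(L'),\qquad 2\kappa=\mathrm{area}\{\ell\le1\}+O(L^{-3}).$$
Applying (5.1) to $L$ and $L'$ gives
$$N_X(L)=c_XL^2+O\big(L(\log L)^{2/3-\gamma+2\epsilon}\big).$$
Since $\epsilon$ is arbitrary, theorem 1.2 follows. $\square$

## §6. Proof of Theorem 1.1

**6.1.** Let $X$ be the modular torus. We use the classical correspondence between its simple closed geodesics and Markoff triples ([Co]; see also [MR1]). A triple with largest entry $m\ge5$ accounts for six geodesics of trace $3m$. The triples $(1,1,1)$ and $(1,1,2)$ account for three each, and there are no others.

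Thus for $x\ge2$,
$$6M(x)-6=N_X(L),\qquad L=2\operatorname{arccosh}(3x/2)=2\log3x+O(x^{-2}).$$
By theorem 1.2,
$$M(x)=\tfrac23c_X(\log3x)^2+O\big(\log x\,(\log\log x)^{-5/6+\epsilon}\big).$$
Comparison with Zagier's formula shows that $\frac23c_X=C_0$. $\square$

**6.2.** To obtain the corollary, put $\Lambda=\log3m_n$. Since $M(m_n-1)<n\le M(m_n)$, theorem 1.1 gives
$$n=C_0\Lambda^2+O\big(\Lambda(\log\Lambda)^{-5/6+\epsilon}\big).$$
Hence $\Lambda=\sqrt{n/C_0}+O((\log n)^{-5/6+\epsilon})$. Exponentiating gives the result. $\square$

## §7. Exceptional Tori

**7.1.** We prove theorem 1.3. Choose the slope map so that the given geodesic is $u=(1,0)$, and let $w=(0,1)$. Let $\sigma_j$ be the sector $(u,w+ju)$, and let $v=\lim v_{\sigma_j}$. The limit exists by corollary 3.4(a).

Represent $u$ by a diagonal matrix $U$ with first entry $e^{\ell(u)/2}$, and represent $w$ by a matrix $V$ with upper left entry $a$. Since $t(w+ju)=|\mathrm{tr}(U^jV)|$, we have
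$$v(u)=\ell(u),\qquad v(w)=2\log|a|.$$

Twisting by $\tau$ along $u$, with a suitable choice of sign, multiplies $V$ on the left by $\mathrm{diag}(e^{\tau/2},e^{-\tau/2})$. This fixes $v(u)$ and adds $\tau$ to $v(w)$. So $v(w)/v(u)$ is rational for a dense set of $\tau$.

**7.2.** Let $X$ be one of these twisted surfaces. Write $v=\omega\xi$, where $\omega>0$ and $\xi:\mathbf Z^2\to\mathbf Z$ is linear and onto. Let $q$ be a large prime, and put $j=\lceil C_2\log q\rceil$ with $C_2$ a large constant. By corollary 3.4,
$$|\ell(k)-v(k)|\le q^{-3}|k|\qquad\text{for }k\in\sigma_j.$$

On the segment $\{\xi=q\}\cap\sigma_j$, the second coordinate runs from $0$ to $q/\xi(w+ju)\asymp q/\log q$. The integer points of the line $\xi=q$ have constant spacing. So the segment contains $\gg q/\log q$ integer points.

An imprimitive one among them is divisible by $q$, and so has second coordinate $0$. Thus all but at most one are primitive. They all have size $O(q)$, and hence length $\omega q+O(q^{-2})$.

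Consequently $N_X$ increases by $\gg q/\log q$ on an interval of length $O(q^{-2})$ about $\omega q$. On this interval $c_XL^2$ changes by $O(1/q)$. At one of its two ends we must have $|N_X(L)-c_XL^2|\gg L/\log L$. $\square$

## §8. Some Questions

Theorems 1.2 and 1.3 leave a gap of $(\log L)^{2/3+\epsilon}$. It arises in §5.4, where no cancellation in $\mu(k)$ is used. Nearly the same gap remains in the estimates for the summatory function of Euler's $\varphi$. Is the error in theorem 1.2 always $O(L(\log L)^{-1+\epsilon})$?

Zagier's data suggest that the error on the modular torus is much smaller than our bound. The proof of lemma 4.3 shows that the one-sided tangents at the corners of its unit ball have irrational slope. Can the tangent at an irrational direction have rational slope? Is there a power saving in theorem 1.1?

Finally, corollary 1.1 would hold for the list of distinct Markoff numbers, in the form $m_n\sim\frac13e^{\sqrt{n/C_0}}$, if there were only $o(\log x)$ repetitions below $x$. Can this be proved without the uniqueness conjecture?

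## Appendix: A Proof of Lemma 2.3

We use two published results. The first is the case $j=1$ of proposition 1.13(i) in [MRSTT]. Let $\eta,B>0$ and $U\ge2$, and suppose $4\le Y'\le\exp((\log U)^{3/2-\eta})$. Then for each interval $J\subset[U,2U]$,
$$\sum_{p\in J,\ p\text{ prime}}e(Y'/p)=\int_Je(Y'/s)\frac{ds}{\log s}+O_{\eta,B}\big(U(\log U)^{-B}\big).\tag{A}$$
The second is that for $x\ge y\ge2$, the number of integers up to $x$ with no prime factor greater than $y$ is $O(x\exp(-\frac{\log x}{2\log y}))$ ([Te], chapter III.5, theorem 1).

Put $Z=\exp((\log L)^{2/3+\epsilon/2})$. Discard those $k\in I$ which have no prime factor greater than $Z$, and those whose largest prime factor exceeds $Z$ and is repeated. The number discarded is
$$\ll K\exp\big(-\tfrac12(\log L)^{\epsilon/2}\big)+K/Z\ll K(\log L)^{-6}.$$

Each remaining $k$ is uniquely a product $mp$, where the prime $p$ exceeds $Z$ and all prime factors of $m$. Then $f(k)=f(m)f(p)$, and $f(p)$ does not depend on $p$.

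For fixed $m$, the prime $p$ runs over an interval $J\subset[U,2U]$ with $U=K/m$. We may assume $U\ge Z/2$, since otherwise there is no such prime. For a small $\eta=\eta(\epsilon)>0$ we have
$$4\le Y/m\le L^2\le\exp((\log U)^{3/2-\eta}).$$
So (A) applies with $Y'=Y/m$ and $B=11$. Its error term is $O(U(\log L)^{-7})$.

The phase $Y'/s$ has a monotone derivative of size $\asymp Y/(KU)$ on $J$. Integration by parts shows that the integral in (A) is $O(UK/Y)$, which is again $O(U(\log L)^{-7})$. Summing $(K/m)(\log L)^{-7}$ over $m\le2K$ proves the lemma. $\square$
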